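\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\AA{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\GG{\mathbb{G}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{definition}
\newtheorem{algo}[Theorem]{}
\newtheorem{Remark}[Theorem]{Remark}
\newenvironment{pf}{\par{\it Proof:}}{\qed\par\medskip}

\begin{document}

\title[Weighted lines and the Nash map]{Weighted lines decide which birational types the Nash map can miss}
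\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Call a variety linearly uniruled if it is birational to a subvariety of a weighted projective space which is covered by weighted lines. We prove that, over any perfect field, an exceptional divisor which is not linearly uniruled defines an irreducible component of the space of arcs centered in the singular locus. In characteristic zero we also prove the converse: every linearly uniruled variety is birational to a divisor missed by the Nash map of some normal isolated singularity. This is the optimal birational form of the theorem of Lejeune-Jalabert and Reguera on divisors which are not uniruled. The new cases include the general hypersurface of degree $n$ in $\PP^n_\CC$ for $n\geq 6$, and Fano varieties which occur over terminal singularities. In positive characteristic we show that the converse fails, and we give an exact criterion in terms of cones.

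\section{Introduction}

Every exceptional divisor $E$ on a resolution of a variety $X$ determines an irreducible closed subset $N_E$ of the space $X_\infty^{\Sing}$ of arcs centered in $\Sing X$. J. Nash ([Na]) observed that, in characteristic zero, all the irreducible components of $X_\infty^{\Sing}$ arise in this way, from divisors which are essential. The resulting injection from components to essential divisors is the {\it Nash map}. We will say that $E$ is {\it missed} by the Nash map when $N_E$ is not a component.

In 2003, S. Ishii and J. Koll\'ar ([IK]) found essential divisors which are missed. These are hypersurfaces which are covered by lines but are not birationally ruled. Examples with $\dim X=3$ came later ([dF1], [JK]), while J. Fern\'andez de Bobadilla and M. Pe Pereira ([FP]) proved that the Nash map is bijective for surfaces in characteristic zero.

In 2008, M. Lejeune-Jalabert and A. J. Reguera ([LR]) showed that the birational type of $E$ may be enough to settle the question: over an uncountable algebraically closed field of characteristic zero, a divisor which is not uniruled is never missed. T. de Fernex and R. Docampo ([dFD]) extended this to the {\it terminal valuations}, that is, to the exceptional divisors on the minimal models over $X$. Their criterion depends on $X$, and it is empty when $X$ has terminal singularities. Other divisors in the image of the Nash map are described in [BLM], and [dFW] discusses the difficulties in positive characteristic. These results leave open the question of which birational types are never missed.

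In this paper we answer that question in characteristic zero. A {\it weighted line} in $\PP(a_0,\ldots,a_m)$ is a curve parametrized by binary forms of degrees $a_0,\ldots,a_m$. We call $E$ {\it linearly uniruled} if it is birational to a subvariety of such a space which is covered by weighted lines (def. \ref{lines}). After some preparation on cones in section 2, we prove in section 3 that {\it a divisor which is not linearly uniruled is never missed}. This holds over every perfect field, and the proof uses neither resolution of singularities nor the curve selection lemma of [Re]. Conversely, {\it in characteristic zero every linearly uniruled variety is birational to a missed divisor over a normal isolated singularity} (thm. \ref{main}).

In section 4, we show that many uniruled varieties are not linearly uniruled. For instance, if $n\geq 6$, the birational type of a general hypersurface of degree $d$ in $\PP^n_\CC$ is never missed if and only if $d\geq n$, whereas [LR] applies for $d>n$. The Fermat hypersurface of degree $n$, on the other hand, can be missed (cor. \ref{hyp}). We also construct Fano varieties which are never missed, although they occur with arbitrarily large discrepancy over terminal singularities (prop. \ref{beyond}). So our criterion is not a special case of the one in [dFD].

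The appendix deals with positive characteristic. There we prove that a birational type can be missed if and only if a cone over it carries a certain kind of wedge (prop. \ref{cones}). We deduce that, in every characteristic $p>0$, some linearly uniruled surfaces are never missed, and some missed divisors are not separably uniruled (prop. \ref{charp}). Thus the converse needs characteristic zero, and ``uniruled'' cannot be replaced by ``separably uniruled'' in the theorem of [LR]. We do not know how to state the criterion of the appendix in terms of rational curves alone.

Several ideas are borrowed. The use of wedges goes back to [Le], and deforming arcs along the lines of a cone is the idea of [IK], developed in [JK]. Section 4 relies on a theorem of Pukhlikov ([Pu]) and on a multiplicity estimate of the kind used in [BGK]. The finite dimensional deformation rings of the appendix are in the spirit of [Dr], [Re] and [MR].

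\section{Cones, wedges and the Nash map}

\begin{algo}\label{arcs}
Let $k$ be a perfect field. A variety is an integral separated $k$-scheme of finite type. Let $X$ be a variety of dimension $n\geq2$ and let $X_\infty$ be its space of arcs. For a closed set $Z\subsetneq X$, we write $X_\infty^Z$ for the closed set of arcs centered in $Z$. If $X$ is affine and $A$ is a $k$-algebra, the $A$-points of $X_\infty$ are the $k$-homomorphisms $\OO(X)\to A[[t]]$. In particular a {\it wedge} $\Phi:\OO(X)\to L[[s,t]]$, with $L$ a field, is an $L[[s]]$-point of $X_\infty$. Its generic arc specializes to its special arc $\Phi|_{s=0}$.

A {\it divisor over} $X$ is a prime divisor $E$ on a normal variety $Y$ with a birational morphism $Y\to X$. We denote its valuation by $\nu$, or $\nu_E$, and we call it {\it exceptional} if its center lies in $\Sing X$. After shrinking $Y$, we may assume that $Y$ is smooth and affine, with \'etale coordinates $z,y_2,\ldots,y_n$, and that $E=\{z=0\}$. The scheme $Y_\infty^E$ is integral. Its generic point is the arc $\alpha:\OO(Y)\to K[[t]]$ centered at the generic point of $E$ and given by
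$$
\alpha(z)=\sum_{j\geq1}z_jt^j,\qquad \alpha(y_i)=y_i|_E+\sum_{j\geq1}y_{ij}t^j,\qquad K=k(E)(z_j,y_{ij}),\leqno(1)
$$
where the $z_j$ and $y_{ij}$ are indeterminates. It extends to an embedding $\alpha:k(X)\to K((t))$, which depends only on $\nu$ and satisfies $\ord_t\alpha=\nu$. We denote by $P_E$ the corresponding point of $X_\infty$, and by $N_E$ its closure. Since $Y\to X$ is birational, the residue field of $P_E$ is $K$.
\end{algo}

\begin{Definition}
An exceptional divisor $E$ over $X$ belongs to the image of the Nash map if $N_E$ is an irreducible component of $X_\infty^{\Sing}$. Otherwise it is missed. A variety of positive dimension is universally Nash if no exceptional divisor birational to it, over any variety, is missed.
\end{Definition}

The first notion is the usual one when $X$ has a resolution of singularities.

\begin{algo}\label{models}
Let $E$ be a variety of positive dimension. A {\it weighted model} of $E$ is a graded subalgebra
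$$
R=k[x_0,\ldots,x_m]\subset k(E)[\tau],\qquad x_i=u_i\tau^{a_i},\quad u_i\in k(E)^*,\quad a_i\geq1,
$$
whose field of fractions is $k(E)(\tau)$. Every element of $k(E)\tau^j$ is then a quotient of homogeneous elements of $R$. Equivalently, $R$ is the homogeneous coordinate ring of a subvariety of $\PP(a_0,\ldots,a_m)$, with $\gcd(a_0,\ldots,a_m)=1$, which is birational to $E$ and lies in no coordinate hyperplane. No normality is required.

The valuation $\nu=\ord_\tau$ is that of a divisor over the cone $\Spec R$, which is birational to $E$ and centered at the vertex. Its arc $\alpha$ is given by (1) with $z=\tau$, and the restriction of $\alpha$ to $k(E)$ is the generic arc $e:k(E)\to K[[t]]$ of $E$. For $h\in R$ homogeneous, we have
$$
\alpha(h)=t^{\deg h}\gamma(h),\leqno(2)
$$
where $\gamma:R\to K[[t]]$ is a ring homomorphism. Its reduction modulo $t$ is the substitution $\tau\mapsto z_1$, so it is injective.
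\end{algo}

The next lemma attaches a weighted model to an arbitrary divisor over $X$.

\begin{Lemma}\label{coord}
Let $X$ be affine, let $E$ be a divisor over $X$, and let $0\neq h\in\OO(X)$ satisfy $\nu(h)>0$. There exist $x_0,\ldots,x_m\in\OO(X)$, with $x_0\in h\OO(X)$ and $a_i:=\nu(x_i)>0$, and polynomials $G_1,\ldots,G_r\in k[X_0,\ldots,X_m]$ vanishing at $(x_0,\ldots,x_m)$, with $r=m+1-n$, such that:
\begin{itemize}
\item[(i)] $Y=\Spec k[x_1/x_0,\ldots,x_m/x_0]$ is as in \ref{arcs}, with $z=x_1/x_0$.
\item[(ii)] The initial forms $\bar x_i=(x_i/z^{a_i})|_E\,\tau^{a_i}$ generate a weighted model $R=k[X_0,\ldots,X_m]/\wp$ of $E$.
\item[(iii)] Give $X_i$ the weight $a_i$, and let $F_l$ be the part of $G_l$ of lowest weighted degree $d_l$. Then $F_l\in\wp$, and the Jacobian matrix of $F_1,\ldots,F_r$ has rank $r$ at $\wp$. In particular, $\wp$ is a minimal prime of $(F_1,\ldots,F_r)$.
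\end{itemize}
\end{Lemma}

\begin{pf}
Take $Y$ as in \ref{arcs} and write $\OO(Y)=k[z,y_2,\ldots,y_m]$. Replacing $y_i$ by $y_i+1$ if necessary, we may assume that $\nu(y_i)=0$. Choose $0\neq x_0\in h\OO(X)$ such that $x_1:=x_0z$ and $x_i:=x_0y_i$, $i\geq2$, belong to $\OO(X)$. Then (i) and (ii) hold, and $x_0=z^{a_0}u(z,y)$ for some polynomial $u$.

Since $E$ is smooth, the ideal of $Y$ in $\AA^m$ contains polynomials $g_1,\ldots,g_{m-n}$ such that $(\partial g_l/\partial y_i)$ has rank $m-n$ at the generic point of $E$. In
$$
g_1(z,y),\ \ldots,\ g_{m-n}(z,y),\quad X_0-z^{a_0}u(z,y),\leqno(3)
$$
substitute $z=X_1/X_0$ and $y_i=X_i/X_0$, and multiply by a large power of $X_0$. This defines the $G_l$. Now $z$ has weight $1$ and the $y_i$ have weight $0$. So, up to a power of $X_0$, the $F_l$ are the $g_l(0,y)$ and $X_0-z^{a_0}u(0,y)$. As $X_0,z,y$ are coordinates on $\{X_0\neq0\}$, (iii) follows.
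\end{pf}

\begin{Lemma}\label{gener}
In the situation of lemma \ref{coord}, suppose that $h$ vanishes on a closed set $Z$ containing the center of $E$, and that $N_E$ is not an irreducible component of $X_\infty^Z$. Then there exist a valuation ring $(A,\mathfrak m)$ with algebraically closed field of fractions and residue field $L\supset K$, and a $k$-homomorphism $\beta:\OO(X)\to A[[t]]$ which reduces to $\alpha$ modulo $\mathfrak m$, with the following property. Writing $\beta(x_i)=\sum_jx_{ij}t^j$, we have $x_{00}=0$, and the elements $x_{ij}$ with $j<a_i$ belong to $\mathfrak m$ and are not all zero.
\end{Lemma}

\begin{pf}
There is a point $Q\neq P_E$ of $X_\infty^Z$ which specializes to $P_E$. Let $A$ be a valuation ring of an algebraic closure of the residue field of $Q$ which dominates the local ring of $\overline{\{Q\}}$ at $P_E$. Let $\beta$ be the resulting $A$-point of $X_\infty$. It reduces to $\alpha$. Hence $x_{ij}\in\mathfrak m$ for $j<a_i$, and $x_{ia_i}$ is a unit. We have $x_{00}=0$ because $Q$ is centered in $Z$.

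Suppose that $x_{ij}=0$ whenever $j<a_i$. Then $\beta(x_i)$ is the product of $t^{a_i}$ and a unit. So $\beta$ extends to $\OO(X)[1/x_0]\to A[[t]][1/t]$, and this extension maps $\OO(Y)$ into $A[[t]]$ and $z$ into $tA[[t]]$. Therefore $Q\in N_E$, and $Q=P_E$, a contradiction.
\end{pf}

We now go in the opposite direction, from cones to missed divisors.

\begin{Definition}
Let $R$ be a weighted model. An escaping wedge on $R$ is a wedge $\Phi:R\to L[[s,t]]$, with $L\supset K$ and $\Phi|_{s=0}=\alpha$, such that $t$ divides $\Phi(x_0)$ and $\ord_t\Phi(x_i)<a_i$ for some $i$.
\end{Definition}

\begin{Proposition}\label{contract}
If a weighted model $R$ of $E$ has an escaping wedge, then $E$ is birational to a missed exceptional divisor over an affine variety $X$. If $E$ is not birationally ruled, $X$ can be chosen normal. If $k$ has characteristic zero, $X$ can be chosen normal with only one singular point.
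\end{Proposition}

\begin{pf}
Let $o$ be the center of $\nu=\ord_\tau$ on the normalization of $\Spec R$, and let $\OO$ be its local ring. The wedge $\Phi$ is injective, because $\alpha$ is. Since $L[[s,t]]$ is normal and $\Phi|_{s=0}=\alpha$, it extends to a local homomorphism $\OO\to L[[s,t]]$.

It is enough to find an affine variety $X$ with function field $\Frac R$, and a singular closed point $x\in X$, such that
$$
\OO(X)\subset\OO\qquad\text{and}\qquad \mathfrak m_x\subset\sqrt{x_0\OO}.\leqno(4)
$$
Indeed, $\nu$ is then centered at $x$, and $\Phi$ is a wedge on $X$ with special arc $P_E$. Its generic arc is centered at $x$, since $t$ divides $\Phi(x_0)$. It differs from $P_E$, since its valuation $\ord_t\Phi$ differs from $\nu$ on some $x_i$. So $N_E$ is not a component of $X_\infty^{\Sing}$.

In general, take $X=\Spec k[x_0^2,x_0^3,x_0^2x_1,\ldots,x_0^2x_m]$, and let $x$ be its vertex. The nonunits of $\OO_{X,x}$ have value at least $2a_0$. So $x_0$ does not belong to $\OO_{X,x}$, although it is integral over it. Thus $x$ is singular, and (4) holds.

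Condition (4) still holds for the normalization of $X$ and the center of $\nu$ on it. By [Ab] prop. 4, a divisor centered at a regular closed point of a variety of dimension $\geq2$ is birationally ruled. This gives the second assertion.

Suppose now that $k$ has characteristic zero, and let $n=\dim R$. Let $C$ be a normal projective variety containing the normalization of $\Spec R$ as an open subset, and let $\pi:W\to C$ be a projective resolution ([Hi]). Choose an effective Cartier divisor $D_0$ on $C$ whose support contains $\{x_0=0\}$, and a smooth very ample divisor $D_1$ on $W$ such that $K_W+D_1$ is ample. The pull-back to $W$ of an ample divisor is big. So there exist a very ample divisor $H$ on $C$ and a divisor
$$
D\in|\pi^*H-D_1|\qquad\text{with}\qquad D\geq\pi^*D_0+D_1 .
$$
Let $\delta$ be a section defining $D$, and let $\sigma$ be a general section of $\OO_C(H)$. Then $U=\{\sigma\neq0\}$ contains $o$, and $\sigma$ vanishes on no component of $D$. Let $T$ be the total space of $\OO_W(-D_1)$, with its tautological section $y$, and consider the hypersurface
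$$
X'=\{y\sigma=\delta\}\subset T .
$$
The part of $X'$ where $\sigma\neq0$ is isomorphic to $\pi^{-1}(U)$. The rest is a line bundle over $\{\sigma=\delta=0\}$, so it has dimension at most $n-1$. Hence $X'$ is a variety birational to $W$. On $\{y\neq0\}$, the sections of the form $y\sigma$, together with $\delta$, span a linear system without base points. So $X'$ is smooth there, by Bertini's theorem. The singular locus of $X'$ is thus contained in $\{y=\sigma=\delta=0\}$, which has codimension at least two, and $X'$ is normal.

The morphism from $T$ to the affine cone over $(W,D_1)$ is proper, and it is an isomorphism outside the zero section. So $X:=\Spec\OO(X')$ is a normal variety, and $X'\to X$ is an isomorphism outside $X'\cap\{y=0\}\cong D$. The divisor $D$ contains an ample divisor, so it is connected, and it is contracted to a single point $x$. The components of $D_1$ have ample canonical class, hence they are not birationally ruled. By [Ab] again, $\Sing X=\{x\}$. Finally, $\OO(X)\subset\OO(\pi^{-1}(U))=\OO(U)\subset\OO$, and every function vanishing at $x$ vanishes on $D_0\cap U$. This is (4).
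\end{pf}

\section{Divisors which are covered by weighted lines}

In this section $k$ is a perfect field and $E$ is a variety of positive dimension.

\begin{Definition}\label{lines}
A generic line on a weighted model $R$ of $E$ is an injective homomorphism of graded $k$-algebras $\varphi:R\to L[s,t]$, where $L$ is a field and $\deg s=\deg t=1$, such that the induced embedding $k(E)\to L(t/s)$ does not take all its values in $L$. We say that $E$ is linearly uniruled if one of its weighted models has a generic line.
\end{Definition}

Thus the binary forms $\varphi(x_i)$, of degrees $a_i$, parametrize a curve through the generic point of $\Proj R$. They may have common zeros. If $\varphi(k(E))\subset L$, then $\varphi(\tau)^{a_i}$ is a polynomial, so $\varphi(\tau)$ is a linear form. The condition on $k(E)$ therefore says that {\it the $\varphi(x_i)$ are not all scalar multiples of powers of one linear form}. A linearly uniruled variety is uniruled ([Ko2] chap. IV, prop. 1.3).

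\begin{Lemma}\label{easy}
The variety $E$ is linearly uniruled in each of the following cases:
\begin{itemize}
\item[(i)] Some $k$-embedding $k(E)\to L(t)$ maps a finite set of generators $u_1,\ldots,u_m$ of the field $k(E)$ to polynomials which are not all constant. This holds if $E$ is birationally ruled.
\item[(ii)] $E$ has a weighted model $k[X_0,\ldots,X_m]/(F)$ with $\sum a_i\geq\deg F+2$.
\end{itemize}
\end{Lemma}

\begin{pf}
(i) We may assume that the $u_i$ are nonzero. Let $a$ be a bound for their degrees, and let $R=k[\tau,u_1\tau^a,\ldots,u_m\tau^a]$. Send $\tau$ to $s$ and $u_i$ to $u_i(t/s)$.

(ii) Let $L$ be an algebraic closure of $\Frac R$, and let $(\xi_i)\in L^{m+1}$ be the generic point of $\Spec R$. We look for forms $\varphi(x_i)=\xi_it^{a_i}+\sum_{j<a_i}c_{ij}s^{a_i-j}t^j$ which satisfy $F=0$ and $c_{00}=0$. This imposes $\deg F+1$ equations on $\sum a_i$ unknowns, and $c=0$ is a solution. Hence there is a nonzero solution, and it defines a generic line.
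\end{pf}

\begin{Lemma}\label{linewedge}
If $k$ has characteristic zero, a weighted model which has a generic line has an escaping wedge.
\end{Lemma}

\begin{pf}
Let $\varphi:R\to L[s,t]$ be a generic line. Adjoin two indeterminates to $L$, and change $s,t$ linearly so that the point of $L^2$ which they define becomes $(0,1)$. The homomorphism $\varphi_0:R\to L$, $h\mapsto\varphi(h)(0,1)$, is then injective. Now $L$ and $K$ are both extensions of $\Frac R$, through $\varphi_0$ and through the reduction modulo $t$ of the map $\gamma$ in (2). Passing to an algebraic closure of a composite, we may assume that $L$ is algebraically closed, that $K\subset L$, and that $\gamma\equiv\varphi_0$ modulo $t$.

A substitution $t\mapsto t+cs$ does not change $\varphi_0$. So we may also assume that $t$ divides $\varphi(x_0)$. Since $\varphi$ is a generic line, $\ord_t\varphi(x_i)<a_i$ for some $i$.

The map $\gamma$ extends to $\Frac R\to L[[t]]$. The field $L$ is separable, hence formally smooth, over $\Frac R$. So $\gamma$ extends further to a ring homomorphism $\theta:L\to L[[t]]$ which is the identity modulo $t$. Define $\Phi:R\to L[[s,t]]$ by applying $\theta$ to the coefficients of $\varphi$. That is, for $h$ homogeneous of degree $d$,
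$$
\varphi(h)=\sum_{j=0}^dc_js^{d-j}t^j,\qquad\Phi(h)=\sum_{j=0}^d\theta(c_j)s^{d-j}t^j .
$$
Then $\Phi(h)|_{s=0}=\theta(\varphi_0(h))t^d=\gamma(h)t^d=\alpha(h)$, and $\ord_t\Phi(h)=\ord_t\varphi(h)$. So $\Phi$ is an escaping wedge.
\end{pf}

\begin{Theorem}\label{main}
Let $k$ be a perfect field.
\begin{itemize}
\item[(i)] Let $X$ be a variety, let $Z\subsetneq X$ be a closed set, and let $E$ be a divisor over $X$ with center in $Z$. If $E$ is not linearly uniruled, then $N_E$ is an irreducible component of $X_\infty^Z$. In particular, a variety which is not linearly uniruled is universally Nash.
\item[(ii)] Suppose that $k$ has characteristic zero, and let $E$ be a linearly uniruled variety. Then there exist a normal affine variety $X$ with only one singular point, and an exceptional divisor on a resolution of $X$ which is birational to $E$ and is missed by the Nash map. This divisor is essential if $E$ is not birationally ruled.
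\end{itemize}
Hence, in characteristic zero, a variety is universally Nash if and only if it is not linearly uniruled.
\end{Theorem}

\begin{pf}
(i) Suppose that $N_E$ is not a component. We may replace $X$ by an affine open subset meeting the center of $E$, and choose $h\neq0$ vanishing on $Z$. We use the notation of lemmas \ref{coord} and \ref{gener}. Let $v$ be the valuation of $A$. Its value group is divisible, so there exists $0\neq\lambda\in\mathfrak m$ such that
$$
v(\lambda)=\min\left\{\frac{v(x_{ij})}{a_i-j}\ :\ 0\leq i\leq m,\ j<a_i\right\}.
$$
The series
$$
\lambda^{-a_i}\beta(x_i)(\lambda t)=\sum_jx_{ij}\lambda^{j-a_i}t^j
$$
has its coefficients in $A$. Its reduction modulo $\mathfrak m$ is a polynomial $\psi_i\in L[t]$ of degree $a_i$, whose leading coefficient is the coefficient of $t^{a_i}$ in $\alpha(x_i)$. This coefficient is obtained from $\bar x_i$ by the substitution $\tau\mapsto z_1$. We have $\psi_0(0)=0$, and by the choice of $\lambda$ some $\psi_i$ is not a monomial.

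In the relation $G_l(\beta(x_0),\ldots,\beta(x_m))=0$, replace $t$ by $\lambda t$, divide by $\lambda^{d_l}$ and reduce modulo $\mathfrak m$. We get $F_l(\psi_0,\ldots,\psi_m)=0$. So the kernel of the graded homomorphism
$$
k[X_0,\ldots,X_m]\to L[s,t],\qquad X_i\mapsto s^{a_i}\psi_i(t/s),
$$
is a prime ideal containing the $F_l$. Evaluation at $(s,t)=(0,1)$ shows that it is contained in $\wp$. By lemma \ref{coord} (iii), it equals $\wp$. We thus get an injective graded homomorphism $\varphi:R\to L[s,t]$.

If the $\varphi(\bar x_i)$ were scalar multiples of powers of one linear form, this form would be $t$, because $\psi_0(0)=0$. Every $\psi_i$ would then be a monomial, which is not the case. So $\varphi$ is a generic line, and $E$ is linearly uniruled.

(ii) Apply lemma \ref{linewedge} and prop. \ref{contract}. The divisor so obtained is centered at the singular point, so it appears on some resolution. The last assertion follows from [Ab] prop. 4.
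\end{pf}

\section{Uniruled divisors which are never missed}

In this section $k=\CC$. We use the terminology of [KM], and we write $A_V(F)$ for the log discrepancy of a divisor $F$ over $V$.

\begin{algo}\label{setup}
Let $\varphi:R\to L[s,t]$ be a generic line on a weighted model of $E$. We may take for $L$ the algebraic closure of a finitely generated extension of $\CC$. Let $V$ be a $\QQ$-factorial projective variety birational to $E$, with canonical singularities. Then $\varphi$ induces a dominant morphism $f:\PP^1_L\to V$. The number $\deg f^*D$ is nonnegative if $D$ is pseudoeffective, and positive if $D$ is ample.

For $x\in\PP^1(L)$, let $w_x$ be the restriction of $\ord_x$ to $\CC(V)$. So $w_x(D)$ is the coefficient of $f^*D$ at $x$. The point $x$ and the map $f$ are defined over a finitely generated field $L_0$, and $\ord_x$ is a divisorial valuation of $L_0(t/s)$ over $\CC$. By Abhyankar's inequality and [KM] lemma 2.45, $w_x$ is either trivial or of the form $c_x\nu_{F_x}$, where $c_x\geq1$ is an integer and $F_x$ is a divisor over $V$. We set $A_x=1$ in the first case and $A_x=c_xA_V(F_x)$ in the second. Thus $A_x\geq1$ for every $x$.
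\end{algo}

\begin{Lemma}\label{ineq}
With this notation:
\begin{itemize}
\item[(i)] $\sum_x(A_x-1)\leq-\deg f^*K_V-2$.
\item[(ii)] There exist a big Weil divisor $M$ on $V$, an effective $\QQ$-divisor $\Delta\sim_\QQ M$, and numbers $b_x$, almost all zero, such that
$$
\sum_xb_x=\deg f^*M-1\qquad\text{and}\qquad b_x\leq w_x(\Delta)\ \text{ for all }x.
$$
Moreover $b_x\leq A_x-1$ whenever $w_x$ is trivial or $F_x$ is a divisor on $V$.
\end{itemize}
\end{Lemma}

\begin{pf}
(i) Fix a finite set $\Sigma$ of points $x$ with $w_x$ nontrivial. Let $V'\to V$ be a projective resolution on which the $F_x$, $x\in\Sigma$, are divisors, and let $f'$ be the lifting of $f$. Put $d=\dim V$. We have
$$
\Omega^d_{\PP^1_L/\CC}=\left(\Omega^d_{L/\CC}\otimes_L\OO_{\PP^1_L}\right)\oplus\left(\Omega^{d-1}_{L/\CC}\otimes_L\Omega^1_{\PP^1_L/L}\right).
$$
The extension $\CC(V)\subset L(t/s)$ is separable, and $\CC(V)\not\subset L$. So the pull-back of a nonzero $d$-form is a product of $d$ independent $1$-forms, not all of which vanish on $\partial/\partial(t/s)$. Its second component is therefore nonzero. Applying a suitable linear form on $\Omega^{d-1}_{L/\CC}$, we get a nonzero map $f'^*\omega_{V'}\to\Omega^1_{\PP^1_L/L}$.

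At the generic point of $F_x$, the sheaf $\omega_{V'}$ is generated by a form $dz\wedge\omega$, where $z$ is an equation of $F_x$ and $\omega$ is regular. So our map vanishes to order at least $c_x-1$ at $x$, and
$$
\deg f'^*K_{V'}+\sum_{x\in\Sigma}(c_x-1)\leq-2 .
$$
The divisor $f'^*K_{V'/V}$ is effective, and its coefficient at $x\in\Sigma$ is $A_x-c_x$. This proves (i).

(ii) Write $x_i=u_i\tau^{a_i}$. Let $M$ be the smallest integral divisor such that $M+\frac1{a_i}\dv(u_i)\geq0$ for every $i$. Its ring of sections contains $R$, so $M$ is big. Let $\Delta=M+\frac1{a_0}\dv(u_0)$. Let $\delta_x$ be the order at $x$ of $\varphi(\tau)$, which is a rational binary form of degree one. Then
$$
\sum_x\delta_x=1,\qquad w_x(u_i)+a_i\delta_x\geq0 .
$$
The numbers $b_x=w_x(M)-\delta_x$ therefore have the first two properties. If $w_x$ is trivial, then $b_x\leq0$. If $F_x$ is a divisor on $V$, put $\mu=\max_i(-\nu_{F_x}(u_i)/a_i)$. Then $c_x\mu\leq\delta_x$, so the integer $b_x=c_x\lceil\mu\rceil-\delta_x$ is less than $c_x=A_x$.
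\end{pf}

A smooth Fano variety $V$ with $\operatorname{Pic}V=\ZZ K_V$ is called {\it divisorially canonical} ([Pu]) if $\nu_F(\Delta)\leq A_V(F)-1$ for every effective $\QQ$-divisor $\Delta\sim_\QQ-K_V$ and every divisor $F$ over $V$ which is not a divisor on $V$.

\begin{Proposition}\label{criteria}
A complex variety $E$ is universally Nash in each of the following cases:
\begin{itemize}
\item[(i)] $K_V+M$ is pseudoeffective for every big divisor $M$ on every smooth projective variety $V$ birational to $E$.
\item[(ii)] $E$ is a conic bundle without rational section over a variety which is not uniruled.
\item[(iii)] $E$ is a divisorially canonical Fano variety.
\end{itemize}
\end{Proposition}

\begin{pf}
By thm. \ref{main}, we may assume that there is a generic line and look for a contradiction.

(i) Take $V$ smooth. If $F_x$ is not a divisor on $V$, then $A_x\geq2$. By lemma \ref{ineq} (i), this happens for finitely many $x$ only. So, on every sufficiently high smooth model $V$, all the $F_x$ are divisors. There $b_x\leq A_x-1$ for all $x$, and lemma \ref{ineq} gives
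$$
\deg f^*(K_V+M)\leq-1 .\leqno(5)
$$
So $K_V+M$ is not pseudoeffective.

(ii) We may assume that the model $V$ in (5) maps to a projective model of the base. Since the base is not uniruled, $f$ factors through the generic fiber $\Gamma$, which is a smooth conic. By (5), $M\cdot\Gamma<2$. As $M$ is big, $M\cdot\Gamma=1$. But a conic with a divisor of degree one has a rational point.

(iii) Take $V=E$. Then $M\sim-eK_V$ with $e\geq1$. If $F_x$ is not a divisor on $V$, we have $b_x\leq w_x(\Delta)\leq e(A_x-c_x)$. So $b_x\leq e(A_x-1)$ for every $x$. With $\eta=-\deg f^*K_V$, lemma \ref{ineq} gives $e\eta-1\leq e(\eta-2)$, which is impossible.
\end{pf}

\begin{Corollary}\label{hyp}
For $n\geq6$, a general hypersurface of degree $d$ in $\PP^n_\CC$ is universally Nash if and only if $d\geq n$. For $n\geq3$, the double cover of $\PP^n_\CC$ branched along a general hypersurface of degree $2n$ is universally Nash. For $n\geq4$, the Fermat hypersurface of degree $n$ in $\PP^n_\CC$ is birational to an essential divisor which is missed by the Nash map.
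\end{Corollary}

\begin{pf}
By [Pu] thm. 2, the general hypersurface of degree $n\geq6$ in $\PP^n$ and the double covers in the statement are divisorially canonical. A smooth hypersurface of degree $d>n$ is not uniruled. One of degree $d<n$ is linearly uniruled by lemma \ref{easy} (ii).

Let $\zeta^n=-1$. In the affine chart $X_1-\zeta X_0=1$, the Fermat hypersurface is given by $g(X_0)+X_2^n+\cdots+X_n^n=0$, where $g=X_0^n+(1+\zeta X_0)^n$ has degree $n-1$. Give $X_0$ the weight $n$ and $X_2,\ldots,X_n$ the weight $n-1$, and homogenize with a new variable of weight $1$. We obtain a weighted model which is a hypersurface of degree $n(n-1)$, and whose weights add up to $n(n-1)+2$. So lemma \ref{easy} (ii) and thm. \ref{main} (ii) apply. The divisor is essential because a smooth hypersurface of degree $n\geq4$ in $\PP^n$ is birationally superrigid ([dF2]), hence not birationally ruled.
\end{pf}

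\begin{Remark}
In particular, the condition of being covered by lines in the examples of [IK] cannot be weakened to uniruledness, even for smooth hypersurfaces. We do not settle the cases of the general quartic threefold and quintic fourfold. They are conjectured in [Pu] to be divisorially canonical.
\end{Remark}

There are no terminal valuations over a variety with terminal singularities. So the next proposition gives birational types to which thm. \ref{main} applies, and which the theorem of [dFD] does not cover.

\begin{Proposition}\label{beyond}
For every integer $\ell\geq2$, there exist a universally Nash Fano variety $V$, and a variety $X$ with an isolated terminal singularity, such that $V$ is an exceptional divisor over $X$ of log discrepancy $\ell$.
\end{Proposition}

\begin{pf}
Let $p$ be a large odd integer. Put $(p_1,p_2,p_3)=(p,p+2,p+4)$, $P=p_1p_2p_3$ and $q_i=P/p_i$. The $p_i$ are pairwise coprime. Choose integers $m_i$ with $m_iq_i\equiv\ell$ modulo $p_i$ and $\ell p_i\leq m_i<(\ell+1)p_i$. Adding $p_1$ to $m_1$ if necessary, we get
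$$
m_1q_1+m_2q_2+m_3q_3=2cP+\ell,
$$
where $c$ is a positive integer bounded independently of $p$. Take $p$ so large that $\varepsilon:=4cp_3/(p_1p_2)$ satisfies $8\ell\varepsilon<1$. Consider the affine hypersurface
$$
S:\quad\sum_{i=1}^3\sum_{j=1}^{m_i}\left(X_{ij}^{4cp_i}+Y_{ij}^{4cp_i}\right)=0,
$$
and let $S^*=S\setminus\{0\}$, which is smooth. Let $\GG_m$ act with weight $q_i$ on $X_{ij}$ and $Y_{ij}$. The sum of the weights exceeds the degree $4cP$ by $2\ell$. So the residue form $\Omega$ generating $\omega_S$ has weight $2\ell$.

Let the quaternion group $Q$ of order $8$ act on all the pairs $(X_{ij},Y_{ij})$ through the maps $(X,Y)\mapsto(\sqrt{-1}X,-\sqrt{-1}Y)$ and $(X,Y)\mapsto(Y,-X)$. This action preserves $S$ and $\Omega$, and it commutes with $\GG_m$. Since the weights are odd, $-1\in Q$ acts as $-1\in\GG_m$. Put
$$
\Gamma=\GG_m\cdot Q,\qquad V=S^*/\Gamma,\qquad X=S/Q .
$$
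Then $V$ is a projective variety with quotient singularities. Let $V^\circ\subset V$ be the image of the locus where $\Gamma$ acts freely. We first establish three properties of $V$.

(a) {\it Every divisor over $V$ with center in $V\setminus V^\circ$ has log discrepancy at least $2\ell$.} Let $g\neq1$ in $\Gamma$ fix a point of $S^*$. Its age is the sum of the $\theta_j\in[0,1)$, where the $\exp(2\pi\sqrt{-1}\theta_j)$ are its eigenvalues on the tangent space. If $g\in\GG_m$, then $g^P=1$. So $g$ preserves the equation of $S$, and some $g^{q_i}$ is a nontrivial $p_i$-th root of unity. The age is then at least $2m_i/p_i\geq2\ell$. If $g\notin\GG_m$, its two eigenvalues on each pair of variables are opposite. The age is then at least $(m_1+m_2+m_3)/2-1\geq2\ell$.

Now (a) follows from the Reid--Tai argument. Locally, $V$ is the quotient of a smooth slice by a finite group acting linearly, and freely in codimension one. Let $F'$ be a divisor over the slice which lies over $F$ with ramification index $\rho$. Its log discrepancy is $\rho A_V(F)$. If $\rho=1$, this is at least the codimension of the fixed space of some $g\neq1$, hence at least the age of $g$. If $\rho>1$, let $g$ be the generator of the inertia group which acts by $\exp(2\pi\sqrt{-1}/\rho)$ on a uniformizer. The eigencoordinates of $g$ have orders at least $\rho\theta_j$ along $F'$, so again $A_V(F)\geq\sum\theta_j$.

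In particular, $V$ is terminal, and $A_V(F)\geq2$ unless $F$ is a divisor on $V$.

(b) {\it There is a homomorphism $\deg:\operatorname{Cl}V\to2\ZZ$ with torsion kernel, which is positive on nonzero effective divisors and satisfies $\deg K_V=-2\ell$.} The graded ring $\OO(S)$ is factorial, since $S$ is a hypersurface of dimension $\geq4$ with an isolated singularity ([Gr] XI, cor. 3.14). So an effective divisor $D$ on $V$ pulls back to the divisor of a function $g_D$, on which $\Gamma$ acts by a character. Let $\deg D$ be its weight. It is even, because $-1$ is a commutator in $Q$. Since $\Gamma/\GG_m\cong(\ZZ/2)^2$, twice a divisor of degree zero is principal. Contracting $\Omega$ with the Euler vector field gives $\deg K_V=-2\ell$. Thus $V$ is a Fano variety.

(c) {\it For every effective $\QQ$-divisor $D$ and every divisor $F$ over $V$, we have $\nu_F(D)\leq\varepsilon\deg D\cdot A_V(F)$.} We may assume that $D$ is integral. At a given point of $S^*$ some coordinate is nonzero. The projection forgetting this coordinate is finite of degree at most $4cp_3$, and it is \'etale at that point. The norm of $g_D$ is a nonzero polynomial of weighted degree at most $4cp_3\deg D$. All weights are at least $p_1p_2$, so its ordinary degree is at most $\varepsilon\deg D$. Since $g_D$ divides its norm, its multiplicity at the point is at most $\varepsilon\deg D$. On a smooth variety, an effective $\QQ$-divisor of multiplicity at most one everywhere is log canonical ([La] prop. 9.5.13). Applying this to the slices, we get (c) from [KM] prop. 5.20.

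Suppose now that $V$ is linearly uniruled, and apply lemma \ref{ineq}. By (b), there is $\eta>0$ such that $\deg f^*D=\eta\deg D$ for every $D$, and $e:=\deg M$ is at least $2$. If $A_x=1$, then $b_x\leq0$. Otherwise $A_x\geq2$, and (c) gives $b_x\leq\varepsilon eA_x\leq2\varepsilon e(A_x-1)$. Since $\sum(A_x-1)\leq2\ell\eta-2$, we get
$$
e\eta-1\leq4\ell\varepsilon\,e\eta<e\eta/2 .
$$
Hence $\eta<2/e\leq1$. It follows that $A_x<2\ell$ for every $x$, so $f$ takes its values in $V^\circ$, by (a). The map $S^*/\GG_m\to V$ is finite and \'etale over $V^\circ$, so $f$ lifts to $S^*/\GG_m$. Over $V^\circ$, the pull-back of $\OO(D)$ to $S^*/\GG_m$ is the $(\deg D)$-th power of the line bundle defined by the $\GG_m$-torsor $S^*$. Therefore $\eta$ is an integer, which contradicts $0<\eta<1$. By thm. \ref{main}, $V$ is universally Nash.

Finally, $Q$ acts freely on $S^*$. So $X$ is smooth outside the vertex, and $\Omega$ generates $\omega_X$. The ring $\OO(X)$, graded by half the weight, is a weighted model of $V$. In this grading $\Omega$ has degree $\ell$. It is thus the product of $\tau^{\ell-1}d\tau$ and a rational form on $V$, and $\ord_\tau$ has log discrepancy $\ell$. The quotient by $Q$ of the weighted blowing-up of $S$ is a proper birational morphism $(S^*\times\AA^1)/\Gamma\to X$, whose exceptional locus is the divisor $V$. Its source is terminal, by the estimate of the ages in (a). As $\ell>1$, $X$ is terminal. The vertex is singular because $V$ is not birationally ruled.
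\end{pf}

\section{Appendix}

In this appendix $k$ is again any perfect field. We show that the converse of prop. \ref{contract} holds in all characteristics, and we use this to test thm. \ref{main} in characteristic $p$.

\begin{algo}\label{data}
Let $O$ be a ring, and give $X_i$ a weight $a_i\geq1$. Let $G_1,\ldots,G_r\in O[X_0,\ldots,X_m]$ have lowest weighted parts $F_1,\ldots,F_r$, of degrees $d_1,\ldots,d_r$. Let $\gamma_0,\ldots,\gamma_m\in O[[t]]$ satisfy $G_l(t^{a_0}\gamma_0,\ldots,t^{a_m}\gamma_m)=0$ for every $l$. Suppose given a set $J$ of $r$ indices such that the matrix $(\partial F_l/\partial X_i)_{i\in J}$, evaluated at $\gamma(0)$, is invertible over $O$.
\end{algo}

\begin{Lemma}\label{implicit}
Let $B$ be an $O$-algebra which is separated and complete for an ideal $I$, and let $c_{ij}\in I$ for $0\leq i\leq m$, $0\leq j<a_i$. There are unique series $v_i$ with coefficients in $I$, with $v_i=0$ for $i\notin J$, such that, setting
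$$
\xi_i=\sum_{j<a_i}c_{ij}t^j+t^{a_i}(\gamma_i+v_i),
$$
each $G_l(\xi)$ is a polynomial in $t$ of degree less than $d_l$.
\end{Lemma}

\begin{pf}
Modulo $I$, $v=0$ is the solution. Suppose that $v$ is a solution modulo $I^q$. Adding series $v_i'$ with coefficients in $I^q$ changes $G_l(\xi)$ by $t^{d_l}\sum_{i\in J}M_{li}v'_i$ modulo $I^{q+1}$, where
$$
M_{li}=t^{a_i-d_l}\frac{\partial G_l}{\partial X_i}(t^{a_0}\gamma_0,\ldots,t^{a_m}\gamma_m)\in O[[t]] .
$$
Modulo $t$, $(M_{li})$ is the matrix in \ref{data}, so it is invertible. Hence $v$ lifts uniquely to a solution modulo $I^{q+1}$.
\end{pf}

Apply the lemma to $B=O[[c]]$, where the $c_{ij}$ are indeterminates. We denote by $D(G,\gamma)$ the quotient of $O[[c]]$ by $c_{00}$ and the $d_1+\cdots+d_r$ coefficients of the $G_l(\xi)$. By uniqueness, the formation of $D(G,\gamma)/(c)^q$ commutes with base change in $O$.

\begin{Lemma}\label{curve}
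Let $R=k[X_0,\ldots,X_m]/\wp$ be a weighted model of codimension $r$, and let $F_1,\ldots,F_r\in\wp$ be weighted homogeneous with Jacobian matrix of rank $r$ at $\wp$. Put $\bar\gamma_i=\gamma(x_i)$, with $\gamma$ as in {\rm(2)}. If $D(F,\bar\gamma)$ has positive dimension, then $R$ has an escaping wedge. This is the case for the hypersurfaces of lemma \ref{easy} (ii).
\end{Lemma}

\begin{pf}
Let $L$ be an algebraic closure of $K$. The equations of $D(F,\bar\gamma)$ define a quotient of $L[[c]]$ of positive dimension. Normalizing a curve in its spectrum, we get a nonzero solution $c_{ij}\in sL[[s]]$. The corresponding series $\xi_i\in L[[s,t]]$ satisfy $F_l(\xi)=0$ and $\xi_i|_{s=0}=\alpha(x_i)$. So the kernel of $X_i\mapsto\xi_i$ is a prime ideal between $(F_1,\ldots,F_r)$ and $\wp$, and it equals $\wp$. The resulting wedge is escaping, because $c_{00}=0$ and $c\neq0$. For a hypersurface, there are $\deg F+1$ equations in $\sum a_i$ variables.
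\end{pf}

\begin{Proposition}\label{cones}
A variety of positive dimension over a perfect field is universally Nash if and only if none of its weighted models has an escaping wedge.
\end{Proposition}

\begin{pf}
One implication is prop. \ref{contract}. For the other, let $E$ be a missed exceptional divisor over $X$, which we may assume affine. We use the notation of lemmas \ref{coord} and \ref{gener}, with $Z=\Sing X$. Write $\alpha(x_i)=t^{a_i}\gamma_i$, with $\gamma_i=\sum_j\gamma_{ij}t^j$. Then $\gamma(0)$ is the generic point of $\Spec R$. So we can choose $J$ as in \ref{data}, with $O=K$.

We first show that $D(G,\gamma)$ has positive dimension. Let $\mathcal S$ be the $k$-scheme of all tuples of series $\gamma'$ which satisfy the equations of \ref{data}, and for which $\gamma'_0(0)$, $\gamma'_1(0)$ and the matrix of \ref{data} are invertible. By (3), near the point $\gamma$, the formulas $z=t\gamma'_1/\gamma'_0$ and $y_i=\gamma'_i/\gamma'_0$ identify $\mathcal S$ with an open subscheme of $Y_\infty^E$. So the local ring of $\mathcal S$ at $\gamma$ is the field $K$. By Hensel's lemma, $\mathcal S$ is the product of an open subscheme of $\{F=0\}$, where $\gamma'(0)$ lies, and the affine space with coordinates $\gamma'_{ij}$, $i\notin J$, $j\geq1$. Hence the $\gamma_{ij}$ with $i\notin J$ and $j\geq0$ are algebraically independent over $k$, and $K$ is finite and separable over the field $K_0$ which they generate.

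Let $I\subset\mathfrak m$ be the ideal of $A$ generated by the $x_{ij}$ with $j<a_i$. It is nonzero, and it is generated by one of them. This generator is not nilpotent in the $I$-adic completion $\widehat A$. Modulo $I$, the series $t^{-a_i}\beta(x_i)$ form a point of $\mathcal S$ which reduces to $\gamma$ modulo $\mathfrak m$. It therefore defines a homomorphism $K\to A/I$. We lift this homomorphism to $K_0\to\widehat A$ by $\gamma_{ij}\mapsto x_{i,a_i+j}$, and then to $K\to\widehat A$ by separability. For this $K$-algebra structure, the $\beta(x_i)$ are the series $\xi_i$ of lemma \ref{implicit} attached to $c_{ij}=x_{ij}$, by uniqueness. They satisfy $G_l=0$, and $x_{00}=0$. So there is a homomorphism $D(G,\gamma)\to\widehat A$ which sends $c_{ij}$ to $x_{ij}$. Thus the ideal $(c)$ is not nilpotent in $D(G,\gamma)$, as claimed.

We now degenerate to the cone. Let $\pi$ be an indeterminate. With the notation of (1), let $\rho:K\to K((\pi))$ be the embedding which fixes $k(E)$ and the $y_{ij}$, and sends $z_j$ to $\pi z_j$. Since $z,y_2,\ldots,y_n$ are \'etale coordinates, $\rho\circ\alpha$ maps $\OO(Y)$ into $K[[\pi]][[t]]$. Modulo $\pi$, it is the restriction to $E$ followed by the generic arc $e$. Now $x_i/z^{a_i}\in\OO(Y)$. Hence
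$$
\gamma_i^\pi=\pi^{-a_i}\rho(\gamma_i),\qquad G_l^\pi=\pi^{-d_l}G_l(\pi^{a_0}X_0,\ldots,\pi^{a_m}X_m)
$$
are data as in \ref{data} over $O=K[[\pi]]$, which reduce modulo $\pi$ to the data $\bar\gamma_i$, $F_l$ of lemma \ref{curve}.

For every $q$, $D(G^\pi,\gamma^\pi)/(c)^q$ is a finite $K[[\pi]]$-module. Its special fiber is $D(F,\bar\gamma)/(c)^q$. After rescaling $c_{ij}$ by $\pi^{a_i}$, its generic fiber is the base change of $D(G,\gamma)/(c)^q$ by $\rho$. Therefore
$$
\dim_KD(F,\bar\gamma)/(c)^q\ \geq\ \dim_KD(G,\gamma)/(c)^q,
$$
and the right hand side is unbounded. We conclude by lemma \ref{curve}.
\end{pf}

\begin{Proposition}\label{charp}
Let $k$ be algebraically closed of characteristic $p>0$.
\begin{itemize}
\item[(i)] There is a missed exceptional divisor over a normal variety which is not separably uniruled.
\item[(ii)] There is a linearly uniruled surface which is universally Nash.
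\end{itemize}
\end{Proposition}

\begin{pf}
(i) Koll\'ar proved that, if $g$ is a general form of degree $pd>n+1$ in $n+1\geq4$ variables, the cover $y^p=g$ of $\PP^n_k$ is not separably uniruled ([Ko1], [Ko2] chap. V, thm. 5.11). In particular it is not birationally ruled. Take $d=3$ and $n=3p-2$. The cover is a weighted hypersurface of degree $3p$, whose weights add up to $3p+2$. So lemma \ref{curve} and prop. \ref{contract} apply.

(ii) Let $C$ be an elliptic curve, let $a\in k(C)$ be a function which is not a $p$-th power, and let $E$ be a surface with function field
$$
k(C)(x,y),\qquad y^{p+1}=x^p+a .
$$
The parametrization $y=t^p$, $x=t^{p+1}-a^{1/p}$ and lemma \ref{easy} (i) show that $E$ is linearly uniruled.

Suppose that a weighted model of $E$ has an escaping wedge $\Phi$. We may assume that $L$ is algebraically closed. Then $\Phi$ embeds $k(E)$ in the local ring of $L[[s,t]]$ at the prime $(s)$, and it reduces to the generic arc $e$ modulo $s$. We claim that $\Phi(k(E))\subset L[[s,t]]$.

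As $C_L$ contains no rational curve, the rational map from $\Spec L[[s,t]]$ to $C$ is a morphism, by elimination of indeterminacies (as in [LR], proof of thm. 3.3). It sends the closed point to the generic point of $C$, since $e$ does. So $\Phi(k(C))\subset L[[s,t]]$. The field $k(E)$ is separable over $k(C)$, so $da\neq0$ on $E$. By (1), $\partial_te(a)$ is then a unit. Hence
$$
\Phi(y)^p\,\partial_t\Phi(y)=\partial_t\Phi(a)
$$
is a unit of $L[[s,t]]$. It follows that $\Phi(y)$ vanishes along no prime of height one, that is, $1/\Phi(y)\in L[[s,t]]$. This element is a unit, because $e(1/y)$ is. So $\Phi(y)\in L[[s,t]]$, and $\Phi(x)\in L[[s,t]]$ by normality. Every nonzero element of $k(C)[x,y]$ is mapped to a unit by $e$, hence also by $\Phi$. This proves the claim.

Consequently each $\Phi(x_i)=\Phi(u_i)\Phi(\tau)^{a_i}$ is the product of a unit and $\Phi(\tau)^{a_i}$. Since $t$ divides $\Phi(x_0)$, we have $\ord_t\Phi(\tau)\geq1$, and so $\ord_t\Phi(x_i)\geq a_i$ for every $i$. This is a contradiction. By prop. \ref{cones}, $E$ is universally Nash.
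\end{pf}

\vskip5mm

\noindent{\bf References.}

\begin{itemize}
\item[{[Ab]}] S.S. Abhyankar, {\em On the valuations centered in a local domain}, Amer. J. Math. 78, 321-348 (1956).

\item[{[BGK]}] C.P. Boyer, K. Galicki, J. Koll\'ar, {\em Einstein metrics on spheres}, Ann. of Math. 162, 557-580 (2005).

\item[{[BLM]}] D. Bourqui, K. Langlois, H. Mourtada, {\em The Nash problem for torus actions of complexity one}, arXiv:2203.13109.

\item[{[dF1]}] T. de Fernex, {\em Three-dimensional counter-examples to the Nash problem}, Compositio Math. 149, 1519-1534 (2013).

\item[{[dF2]}] T. de Fernex, {\em Birationally rigid hypersurfaces}, Invent. Math. 192, 533-566 (2013); erratum, Invent. Math. 203, 675-680 (2016).

\item[{[dFD]}] T. de Fernex, R. Docampo, {\em Terminal valuations and the Nash problem}, Invent. Math. 203, 303-331 (2016).

\item[{[dFW]}] T. de Fernex, S.-H. Wang, {\em Arcs on rational double points in arbitrary characteristic}, arXiv:2508.12423.

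\item[{[Dr]}] V. Drinfeld, {\em On the Grinberg-Kazhdan formal arc theorem}, arXiv:math/0203263.

\item[{[FP]}] J. Fern\'andez de Bobadilla, M. Pe Pereira, {\em The Nash problem for surfaces}, Ann. of Math. 176, 2003-2029 (2012).

\item[{[Gr]}] A. Grothendieck, {\em Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland (1968).

\item[{[Hi]}] H. Hironaka, {\em Resolution of singularities of an algebraic variety over a field of characteristic zero}, Ann. of Math. 79, 109-203 and 205-326 (1964).

\item[{[IK]}] S. Ishii, J. Koll\'ar, {\em The Nash problem on arc families of singularities}, Duke Math. J. 120, 601-620 (2003).

\item[{[JK]}] J.M. Johnson, J. Koll\'ar, {\em Arc spaces of $cA$-type singularities}, J. Singul. 7, 238-252 (2013).

\item[{[Ko1]}] J. Koll\'ar, {\em Nonrational hypersurfaces}, J. Amer. Math. Soc. 8, 241-249 (1995).

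\item[{[Ko2]}] J. Koll\'ar, {\em Rational curves on algebraic varieties}, Ergebnisse der Mathematik 32, Springer (1996).

\item[{[KM]}] J. Koll\'ar, S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge Univ. Press (1998).

\item[{[La]}] R. Lazarsfeld, {\em Positivity in algebraic geometry II}, Springer (2004).

\item[{[Le]}] M. Lejeune-Jalabert, {\em Arcs analytiques et r\'esolution minimale des singularit\'es des surfaces quasi-homog\`enes}, Lecture Notes in Math. 777, 303-336, Springer (1980).

\item[{[LR]}] M. Lejeune-Jalabert, A.J. Reguera, {\em Exceptional divisors which are not uniruled belong to the image of the Nash map}, arXiv:0811.2421; J. Inst. Math. Jussieu 11, 273-287 (2012).

\item[{[MR]}] H. Mourtada, A.J. Reguera, {\em Mather discrepancy as an embedding dimension in the space of arcs}, Publ. Res. Inst. Math. Sci. 54, 105-139 (2018).

\item[{[Na]}] J. Nash, {\em Arc structure of singularities}, Duke Math. J. 81, 31-38 (1995).

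\item[{[Pu]}] A.V. Pukhlikov, {\em Birational geometry of Fano direct products}, Izv. Math. 69, 1225-1255 (2005).

\item[{[Re]}] A.J. Reguera, {\em A curve selection lemma in spaces of arcs and the image of the Nash map}, Compositio Math. 142, 119-130 (2006).
\end{itemize}

\end{document}
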